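\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\newcommand\E{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\LL{{\mathbb L}}
\newcommand\F{{\mathcal F}}
\newcommand\G{{\mathcal G}}
\newcommand\HH{{\mathcal H}}
\newcommand\A{{\mathcal A}}
\newcommand\Id{{\rm Id}}
\newcommand\ind{{\bf 1}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Notation}{Notation}[section]
\newtheorem{Comment}{Comment}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Necessary and sufficient conditions for rates in the conditional invariance principle for stationary sequences}
\author{Claude}
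\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the stationary sequences whose partial sums can be approximated at a given polynomial rate by a Brownian motion independent of the past. Let $p>2$ and $\beta>1/p$. For an adapted sequence in $\LL^p$, the maximal error up to time $n$ can be made $O(n^\beta)$ in $\LL^p$ if and only if the conditional mean and the conditional standard deviation of the $n$-th partial sum are within $O(n^\beta)$ of their Brownian values in $\LL^p$. This is also equivalent to the same bound for the conditional Wasserstein distance of order $p$. No mixing condition and no representation by independent innovations are needed. The underlying inequality holds for non-adapted random vectors, and gives the Koml\'os--Major--Tusn\'ady rate $o(n^{1/p})$ for every $p>2$ under a projective criterion. We also find the exact exponent of the transportation cost of any order $p\geq2$ in the conditional central limit theorem.

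\medskip
\noindent{\it MSC2020 subject classifications:} 60F17; 60F05; 60G10; 60G44.
\end{abstract}

\section{Introduction}

Consider a strictly stationary sequence $(X_i)_{i\in\Z}$ of centered, square integrable real random variables, its partial sums $S_n=X_1+\cdots+X_n$ and its past $\F_0=\sigma(X_i,i\leq0)$. We write $P_{S_n|\F_0}$ for the law of $S_n$ given $\F_0$, $G_v$ for the centered normal law with variance $v$, and $W_p$ for the Wasserstein distance of order $p$.

Dedecker and Merlev\`ede \cite{DM02} characterized the conditional central limit theorem by three properties: the conditional mean of $S_n/\sqrt n$ tends to $0$, its conditional second moment converges, and $S_n^2/n$ is uniformly integrable. The results on rates that we know of give sufficient conditions only. For bounded variables, Dedecker, Merlev\`ede and Rio \cite{DMR22} proved that
\begin{equation}\label{source}
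\sup_{n\geq1}\E\big(W_2^2(P_{S_n|\F_0},G_{n\sigma^2})\big)<\infty
\quad\text{if}\quad\sum_{k\geq1}k^2\theta_{X,4,4}(k)<\infty ,
\end{equation}
where $\sigma^2$ is the limiting variance and $\theta_{X,4,4}$ is a dependence coefficient involving products of up to four variables. Wasserstein bounds under other dependence conditions are given in \cite{FKS,HL,Ji}.

One reason for estimating this conditional cost is the strong invariance principle. For independent and identically distributed (iid) variables in $\LL^p$, $p>2$, there is a Brownian motion $B$ such that $\max_{k\leq n}|S_k-B_k|$ is $o(n^{1/p})$ almost surely (Koml\'os, Major and Tusn\'ady \cite{KMT}, Major \cite{Ma}). The error can also be made $O(n^{1/p})$ in $\LL^p$ (Sakhanenko \cite{Sa}); see \cite{Ei} for vectors. Under dependence, Merlev\`ede and Rio \cite{MR12} couple successive block sums with normal variables by conditional quantile transformations. With \eqref{source}, this leads to the rate $n^{1/p}$, up to logarithms, for $p\leq4$ \cite{DMR23}. The results under projective criteria in \cite{DDM,DMP,Wu07} also stop at $n^{1/4}$. Berkes, Liu and Wu \cite{BLW} reached every $p>2$ for functions of an iid sequence. For that class, Li and Wu \cite{LW} recently found the critical decay of the physical dependence coefficients, in any dimension.

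In this paper we show that the rate is determined by the first two conditional moments of $S_n$. Let $X_0\in\LL^p$ with $p>2$, and let $\beta>1/p$. We prove that the following three statements are equivalent.
\begin{enumerate}
\item[(i)] $\|\E(S_n|\F_0)\|_p+\big\|\sqrt{{\rm Var}(S_n|\F_0)}-\sigma\sqrt n\,\big\|_p=O(n^\beta)$.
\item[(ii)] $\|W_p(P_{S_n|\F_0},G_{n\sigma^2})\|_p=O(n^\beta)$.
\item[(iii)] There is a Brownian motion $B$ with variance $\sigma^2$, independent of $\F_0$, such that $\|\max_{k\leq n}|S_k-B_k|\|_p=O(n^\beta)$.
\end{enumerate}
Thus the whole path can be transported at the same rate as its endpoint. The equivalence of (i) and (iii) is a quantitative form, without loss, of L\'evy's characterization of Brownian motion. The range $\beta>1/p$ is optimal, since the equivalence fails at $\beta=1/p$. At this endpoint a summable version of (i) is sufficient, and it gives the error $o(n^{1/p})$ almost surely. The moment case of the Koml\'os--Major--Tusn\'ady theorem and Theorem 2.1 of \cite{LW} are particular cases. Finally, for every $p\geq2$ and all exponents, we show that the exponent in (ii) is the larger of the exponent in (i) and the exponent of a tail term. This is the counterpart, for rates, of the three conditions of \cite{DM02}.

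The Brownian motion is built from small dyadic blocks to large ones. The sum over a block is embedded in a continuous martingale, and the variance of the second half of the block is rescaled so that the total bracket becomes deterministic. This produces an exactly normal variable. The Brownian motions already built on the two halves are then modified so that their concatenation ends at this variable.

Several of these ideas have antecedents. Martingale embeddings are used for transportation bounds in \cite{EMZ}, and completing a martingale to a deterministic variance is a classical device (see \cite{Bo82}). The modification step uses F\"ollmer's drift \cite{Fo}, as in the proofs of Talagrand's inequality in \cite{FU,Le}. The closest construction is that of Li and Wu \cite{LW}. They also merge blocks upwards, move endpoint errors into the last sub-block, and restore the remaining coordinates given the total. Their blocks are independent, with deterministic covariances. Here the blocks are dependent and their covariances are random.

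Section \ref{results} contains the statements and Section \ref{examples} three classes of examples. The proofs are in Section \ref{proofs}, except for the lemma on the modification of a Brownian motion, which is in Section \ref{annex}. We write $a_n\ll b_n$ for $a_n=O(b_n)$. The Euclidean norm is $|\cdot|$, and $\|\cdot\|$ is the operator norm of a matrix.

\section{Rates in the conditional invariance principle}\label{results}

Let $Y=(Y_i)_{i\in\Z}$ be a strictly stationary sequence with values in a Polish space. Put $\F_k=\sigma(Y_i,i\leq k)$ and $\E_k=\E(\cdot|\F_k)$. Let $X_k=f((Y_{k+i})_{i\in\Z})$ be square integrable with values in $\R^d$. The sequence is {\it adapted} if $X_0$ is $\F_0$-measurable; the choice $Y=X$ is that of the introduction. We assume that the probability space carries a uniform variable $U$ independent of $Y$.

Fix a nonnegative symmetric matrix $\Sigma$, possibly singular. For two such matrices let
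\[
D(V,V')=\sup_{|u|=1}\big|(u^\top Vu)^{1/2}-(u^\top V'u)^{1/2}\big| .
\]
For $d=1$, this is the distance between the standard deviations.

\begin{Definition}
For $p\geq2$ and $X_0\in\LL^p$, let
\begin{align*}
\rho_p(n)&=\|\E_0(S_n)\|_p+\big\|D\big({\rm Var}(S_n|\F_0),n\Sigma\big)\big\|_p+\|S_n-\E_n(S_n)\|_p ,\\
w_p(n)&=\big\|W_p(P_{S_n|\F_0},G_{n\Sigma})\big\|_p+\|S_n-\E_n(S_n)\|_p ,\\
\kappa_p(n)&=\inf\big\|\max_{k\leq n}|S_k-B_k|\big\|_p .
\end{align*}
The infimum is over the Brownian motions $(B_t)_{t\leq n}$ with covariance $\Sigma$ that are independent of $\F_0$ and measurable with respect to $\F_n\vee\sigma(U)$.
\end{Definition}

In the adapted case $S_n-\E_n(S_n)=0$, and the measurability requirement does not change the infimum. Our main result is the following characterization.

\begin{Theorem}\label{thEquiv}
Let $p>2$ and $X_0\in\LL^p$. Let $(b_n)$ be a positive sequence such that $n^{-\beta}b_n$ is nondecreasing for some $\beta>1/p$. Then
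\[
\rho_p(n)=O(b_n)\iff w_p(n)=O(b_n)\iff\kappa_p(n)=O(b_n).
\]
The same holds with $o$ in place of $O$.
\end{Theorem}

It follows from a two-sided inequality, which also covers the rate $n^{1/p}$.

\begin{Theorem}\label{thIneq}
There is a Brownian motion $(B_t)_{t\geq0}$ with covariance $\Sigma$, independent of $\F_0$, such that the following holds for every $p>2$ with $X_0\in\LL^p$.
\begin{enumerate}
\item[(a)] For every $n\geq1$, we have $\rho_p(n)\leq2w_p(n)\leq6\kappa_p(n)$ and
\begin{equation}\label{mainineq}
\kappa_p(n)+\big\|\max_{k\leq n}|S_k-B_k|\big\|_p\leq C\,n^{1/p}\Big(\|X_0\|_p+\sum_{j\geq0:\,2^j\leq n}2^{-j/p}\rho_p(2^j)\Big).
\end{equation}
The constant $C$ depends only on $p$, $d$ and the ratio of the extreme nonzero eigenvalues of $\Sigma$.
\item[(b)] If
\begin{equation}\label{series}
\sum_{j\geq0}2^{-j/p}\rho_p(2^j)<\infty ,
\end{equation}
then $\max_{k\leq n}|S_k-B_k|=o(n^{1/p})$ almost surely.
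\end{enumerate}
\end{Theorem}

\begin{Comment}
One Brownian motion achieves the rates of Theorem \ref{thEquiv} for all $n$ and all $p$. It remains a Brownian motion conditionally on $\F_0$. For a Markov chain, (b) therefore holds from almost every starting point. Some link between $B$ and the past is needed for any converse: if the $X_i$ are iid and $\F_0$ is generated by the whole sequence, then $\rho_p(n)$ is of order $\sqrt n$.
\end{Comment}

\begin{Comment}
Series such as \eqref{series} go back to Maxwell and Woodroofe \cite{MW}. With the weights $2^{-j/p}$ they appear in the maximal inequalities of \cite{Wu07} and \cite{MP}. The next proposition shows that the series in \eqref{mainineq} cannot be replaced by its largest term.
\end{Comment}

\begin{Proposition}\label{propEnd}
For every $p>2$ there is an adapted real sequence in $\LL^p$ such that, with $\Sigma=1$, one has $w_p(n)\ll n^{1/p}$ and $\limsup_n n^{-1/p}\kappa_p(n)=\infty$.
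\end{Proposition}

The criterion can be stated without reference to a normal law or to a limiting variance.

\begin{Corollary}\label{corForget}
Let $(X_k)$ be adapted, centered and in $\LL^p$, and let $1/p<\beta<1/2$. There is a matrix $\Sigma$ for which $\kappa_p(n)\ll n^\beta$ if and only if $\|W_p(P_{S_n|\F_0},P_{S_n})\|_p\ll n^\beta$.
\end{Corollary}

We now turn to exponents below $1/p$, which is the range of the quadratic cost. There the tails of $S_n$ matter. Set
\[
t_p(n)=\big\|(|S_n|-\sqrt n\log n)_+\big\|_p .
\]

\begin{Theorem}\label{thExp}
Let $p\geq2$, $X_0\in\LL^p$, and let $\Sigma$ be nonsingular. Then
\[
\limsup_{n\to\infty}\frac{\log(1+w_p(n))}{\log n}=\limsup_{n\to\infty}\frac{\log(1+\rho_p(n)+t_p(n))}{\log n}.
\]
If $\beta_p$ is the common value, the Brownian motion of Theorem \ref{thIneq} satisfies $\|S_n-B_n\|_p\ll n^{\beta_p+\varepsilon}$ for every $\varepsilon>0$.
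\end{Theorem}

\begin{Comment}
Theorem \ref{thExp} identifies exponents only, so it does not contain the bound \eqref{source}. It does strengthen its conclusion in another direction. Under the condition in \eqref{source}, and if $\sigma>0$, a single Brownian motion satisfies $\|S_n-B_n\|_2\ll n^\varepsilon$ for every $\varepsilon>0$.
\end{Comment}

\section{Examples}\label{examples}

\subsection{Martingales and projective criteria}

For martingale differences in $\LL^p$ with $\E_0(X_1X_1^\top)=\Sigma$, one has $\rho_p(n)=0$. The error is then $o(n^{1/p})$ almost surely and at most $Cn^{1/p}\|X_0\|_p$ in $\LL^p$, as in the iid case. More generally, for $d=1$, $\Sigma=\sigma^2$ and any adapted sequence,
\begin{equation}\label{proj}
\rho_p(n)\leq2\|\E_0(S_n)\|_p+\|\E_0(S_n^2)-n\sigma^2\|_{p/2}^{1/2}.
\end{equation}
So \eqref{series} can be checked on quantities of the type used in \cite{DDM,DMP} for $p\leq4$.

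\subsection{$\theta$-dependent and $\alpha$-mixing sequences}

Let $(X_k)$ be real, adapted and centered, with $|X_0|\leq1$. Put
\[
\theta(k)=\sup_{j\geq i\geq k}\max\big(\|\E_0(X_i)\|_1,\ \|\E_0(X_iX_j)-\E(X_iX_j)\|_1\big).
\]
For $Y=X$ this is the coefficient $\theta_{X,2,2}(k)$ of \cite{DMR22}. It is at most four times the strong mixing coefficient. It can also be bounded for the $\alpha$-dependent and $\tau$-dependent sequences of \cite[Section 3]{DMR22}. We take $\sigma^2=\sum_{k\in\Z}\E(X_0X_k)$.

\begin{Corollary}\label{corTheta}
\begin{enumerate}
\item[(a)] If $\theta(k)\ll k^{-a}$ with $a>1$, then $\|\max_{k\leq n}|S_k-B_k|\|_p\ll n^{1-a/p}$ for every $p>a+1$.
\item[(b)] If $p>2$ and $\sum_{k\geq1}(\theta(k)/k)^{1/p}<\infty$, then $\max_{k\leq n}|S_k-B_k|$ is $o(n^{1/p})$ almost surely and $O(n^{1/p})$ in $\LL^p$.
\end{enumerate}
\end{Corollary}

For $\theta(k)\ll k^{-a}$, (b) gives every exponent larger than $1/(a+1)$. This threshold is optimal by \cite[Theorem 2.2]{DMR14}. For $a\leq3$ it is reached in \cite{DMR23}, with explicit logarithmic factors.

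\begin{proof}
If $c_k\geq0$, $g_k\in[0,1]$ and $r\geq1$, then $(\sum_kc_kg_k)^r\leq r\sum_k(c_1+\cdots+c_k)^{r-1}c_kg_k$. Use this first with $r=p$, $c_k=1$ and $g_k=|\E_0(X_k)|$. Use it next with $r=p/2$, $c_k=k$ and
\[
g_k=\frac1{2k}\sum_{i=1}^k|\E_0(X_iX_k)-\E(X_iX_k)| .
\]
The $i$-th term of this sum has mean at most $\min(\theta(i),2\theta(k-i))$, so that $\E g_k\leq\theta(\lceil k/2\rceil)$. Also $|\E S_n^2-n\sigma^2|\leq2\sum_k(k\wedge n)\theta(k)$. By \eqref{proj},
\[
\rho_p(n)\ll\Big(\sum_{k\leq n}k^{p-1}\theta(k)\Big)^{1/p}+\Big(\sum_{k\geq1}(k\wedge n)\theta(k)\Big)^{1/2}.
\]
In case (a) this is $O(n^{1-a/p})$, and $1-a/p>1/p$. In case (b), the first term contributes at most $C\sum_i2^{i(1-1/p)}\theta(2^i)^{1/p}<\infty$ to \eqref{series}. Moreover $\theta(k)\ll k^{1-p}$, so the second term is $O(n^{(3-p)_+/2}\log(2n))$, and $(3-p)_+/2<1/p$. Theorem \ref{thIneq} applies in both cases.
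\end{proof}

\subsection{Functions of iid sequences}

Assume that the $Y_i$ are iid and that $X_0$ is centered and in $\LL^p$. Let $\vartheta_i=\|X_i-X_i^*\|_p$, where $X_i^*$ is obtained by replacing $Y_0$ with an independent copy. Suppose that $\Theta_k=\sum_{|i|\geq k}\vartheta_i$ is finite. Let $P_k=\E_k-\E_{k-1}$, so that $\|P_kX_i\|_p\leq\vartheta_{i-k}$. Put $d_k=\sum_iP_kX_i$ and $\Sigma={\rm Var}(d_0)$, which is the long-run covariance matrix.

Let $s_n^2=\sum_{k=1}^n\Theta_k^2$ and $c_k=\sum_{i=1}^n\vartheta_{i-k}$. If $k$ is at distance $l\geq1$ from $[1,n]$, then $c_k\leq\Theta_l$. The $c_k$ with $l>n$ add up to at most $n\Theta_n$. Hence $\sum_{k\notin[1,n]}c_k^2\leq3s_n^2$. For $1\leq k\leq n$ we have $\|P_kS_n-d_k\|_p\leq\Theta_k+\Theta_{n+1-k}$. By orthogonality, $\|S_n-\sum_{k=1}^nd_k\|_2\ll s_n$, as in \cite{Wu07}.

Let $S_n'=\E(S_n|Y_1,\dots,Y_n)$. Revealing the other $Y_k$ one at a time and using Burkholder's inequality, we get $\|S_n-S_n'\|_p\ll s_n$. Since $S_n'$ is centered, $\F_n$-measurable and independent of $\F_0$,
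\[
\rho_p(n)\leq4\|S_n-S_n'\|_p+\Big\|S_n'-\sum_{k=1}^nd_k\Big\|_2\ll s_n .
\]
Now $s_{2^j}\leq\sum_{i\leq j}2^{i/2}\Theta_{2^i}$. Therefore \eqref{series} holds when $\sum_{i\in\Z}|i|^{1/2-1/p}\vartheta_i<\infty$, and we recover \cite[Theorem 2.1]{LW}.

\section{Proofs}\label{proofs}

\subsection{Preliminaries}\label{prelim}

\noindent{\it The lower bounds.} Let $p\geq2$. For two laws on $\R^d$, the distance between the means and the distance $D$ between the covariances are both at most $W_2\leq W_p$. Hence $\rho_p(n)\leq2w_p(n)$. Let $B$ be as in the definition of $\kappa_p(n)$. Given $\F_0$, the pair $(S_n,B_n)$ is a coupling of $P_{S_n|\F_0}$ and $G_{n\Sigma}$. Moreover
\[
S_n-\E_n(S_n)=(S_n-B_n)-\E\big(S_n-B_n\,|\,\F_n\vee\sigma(U)\big).
\]
Hence $w_p(n)\leq3\kappa_p(n)$.

\medskip
\noindent{\it Reduction.} Split $X_k$ into its projections on the range and on the kernel of $\Sigma$, and multiply the first one by $\Sigma^{-1/2}$. It is enough to prove the upper bounds for each part. So from now on
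\[
\Sigma=\sigma^2\Id,\qquad\sigma\in\{0,1\}.
\]

\noindent{\it Convex functions.} Let $2<p_0\leq p_1$, or $p_0=p_1=2$. We call $\Phi$ {\it admissible} if $\Phi(s)=\phi(s^2)$, where $\phi$ is convex and increasing on $\R_+$ with $\phi(0)=0$, and
\[
c^{p_0}\Phi(s)\leq\Phi(cs)\leq c^{p_1}\Phi(s)\qquad(c\geq1,\ s\geq0).
\]
Then $\Phi(\cdot/x)$ is admissible for every $x>0$. Unless otherwise stated, constants $C$ depend only on $p_0,p_1,p,d$. By convexity, if $\eta_i>0$, $c\geq1$ and $\sum_i\eta_i\leq c$, then
\begin{equation}\label{jensen}
\Phi\Big(\sum_is_i\Big)\leq c^{p_1-1}\sum_i\eta_i\Phi(s_i/\eta_i).
\end{equation}
Also, $\eta\mapsto\eta\Phi(s/\eta)$ is nonincreasing. We use two classical inequalities (see \cite{BDG,LLP}).
\begin{itemize}
\item Burkholder--Davis--Gundy (BDG). For a discrete or continuous martingale started at $0$, with supremum $M^*$ and total quadratic variation $V$, one has $C^{-1}\E\phi(V)\leq\E\Phi(M^*)\leq C\E\phi(V)$.
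\item Garsia--Neveu. Let $A$ be continuous, nondecreasing, adapted to $(\HH_t)$ and started at $0$, and let $\Theta\geq0$. If $\E(A_\infty-A_\tau|\HH_\tau)\leq\E(\Theta|\HH_\tau)$ for all stopping times $\tau$, then $\E\phi(A_\infty)\leq C\E\phi(\Theta)$.
\end{itemize}

\noindent{\it A Brownian filtration.} Let ${\bf Y}_k=(Y_{k+i})_{i\leq0}$. Take a standard Brownian motion $(\Gamma^0,\Gamma)$ in $\R\times\R^d$, independent of ${\bf Y}_0$. For a suitable measurable $\psi$, the recursion
\[
Y_k=\psi({\bf Y}_{k-1},\Gamma^0_k-\Gamma^0_{k-1}),\qquad k\geq1,
\]
gives $Y$ its prescribed law. We work with this realization. Let $(\G_t)_{t\geq0}$ be the augmented filtration generated by ${\bf Y}_0$ and $(\Gamma^0,\Gamma)$. All its martingales are continuous. For integers $k\geq0$, the operators $\E(\cdot|\G_k)$ and $\E_k$ agree on functions of $Y$. We therefore write $\E_t=\E(\cdot|\G_t)$.

By the transfer theorem \cite[Theorem 6.10]{Ka}, a process built on this space can be realized, with the same joint law with $Y$, as a function of $(Y,U)$. A $\G_n$-measurable process is conditionally independent of $Y$ given $\F_n$, so it can be realized as a function of $({\bf Y}_n,U)$.

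\begin{Notation}
For a square integrable vector $V$, let $\langle V\rangle$ be the total bracket of the martingale $t\mapsto\E_t(V)$. It is a random $d\times d$ matrix. Put $[V]=({\rm tr}\langle V\rangle)^{1/2}$.
\end{Notation}

By the Kunita--Watanabe inequality, almost surely,
\begin{equation}\label{KW}
[V+V']\leq[V]+[V'],\qquad D(\langle V+V'\rangle,\langle V\rangle)\leq[V'] .
\end{equation}
By the inequalities of BDG and Doob, $\|[V]\|_q\leq C_q\|V\|_q$ for $q\geq2$.

\subsection{Martingales attached to dyadic blocks}

A {\it block of level $j\geq0$} is an interval $I=(I^-,I^+]=(k2^j,(k+1)2^j]$ with $k\geq0$ an integer. For $j\geq1$, its left and right halves are $I_1$ and $I_2$.

\begin{Notation}
Let $S_I=\sum_{k\in I}X_k$, and
\[
M_I=\E_{I^+}(S_I)-\E_{I^-}(S_I),\qquad Q_I=S_I-M_I .
\]
Let $N_I=M_I$ if $j=0$, and $N_I=M_I-M_{I_1}-M_{I_2}=Q_{I_1}+Q_{I_2}-Q_I$ if $j\geq1$. Put
\[
\delta_I=D(\langle M_I\rangle,2^j\Sigma),\qquad\xi_I=D(\E_{I^-}\langle M_I\rangle,2^j\Sigma),\qquad\zeta_I=\xi_I+[N_I].
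\]
With the convention $\xi_{I_2}=0$ for $j=0$, put
\[
\chi_I=|Q_I|+\sup_{I^-\leq t\leq I^+}\big(\E_t(\zeta_I^2+\xi_{I_2}^2+|N_I|^2)\big)^{1/2},\qquad
\Xi_I=\sum_{i=0}^j\ \max_{J\subset I\text{ of level }i}\chi_J ,
\]
and $\hat\Xi_I=\Xi_I\ind_{\Xi_I>2^{j/2}}$.
\end{Notation}

By stationarity, the law of each of these variables depends only on the level. We write $\delta_j$, $\chi_j$ and so on when $I=(0,2^j]$. Note that $\zeta_I\leq\chi_I\leq\Xi_I$.

The matrix $\E_{I^-}\langle M_I\rangle$ is the conditional covariance of $M_I$. It follows that $\|\xi_j\|_p\leq\rho_p(2^j)$, and clearly $\|Q_j\|_p\leq\rho_p(2^j)$. With the convention $\rho_p(1/2)=\|X_0\|_p$, we obtain
\begin{equation}\label{chi}
\|\zeta_j\|_p\leq C\big(\rho_p(2^j)+\rho_p(2^{j-1})\big)\quad(p\geq2).
\end{equation}
For $p>2$, Doob's inequality in $\LL^{p/2}$ gives the same bound for $\|\chi_j\|_p$. If $\sigma=1$ and $I$ has level $0$, then
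\begin{equation}\label{one}
1\leq\xi_I+(\E_{I^-}|N_I|^2)^{1/2}\leq2\chi_I .
\end{equation}

Let $I$ have level $j$, and let $k\in I$ be an integer. Let $(k-1,k]=J_0\subset J_1\subset\cdots\subset J_j=I$ be the blocks containing $k$, and put $J_i'=J_{i+1}\setminus J_i$. Then
\begin{equation}\label{tree}
M_I=\sum_{i=0}^jN_{J_i}+\sum_{i=0}^{j-1}M_{J_i'} .
\end{equation}
Applying $\E_k$, we get
\begin{equation}\label{martapprox}
S_k-S_{I^-}-\E_k(M_I)=Q_{J_0}+\sum_{J_i'\text{ left of }k}Q_{J_i'}-\sum_{i=1}^j\E_k(N_{J_i}).
\end{equation}
The norm of this vector is at most $2\Xi_I$.

The next lemma controls the large values of the brackets by a good-$\lambda$ argument \cite{Bu}. For $H\geq2\sqrt d$ and $I$ of level $j$, let
\[
h_I=[M_I]\ind_{[M_I]>H2^{j/2}} .
\]

\begin{Lemma}\label{lemLarge}
Let $\Phi$ be admissible. If $\sigma=0$, then $\E\Phi([M_I])\leq C\E\Phi(\Xi_I)$. If $\sigma=1$, then for every $q\geq1$,
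\[
\E\Phi(h_I)\leq C_q\big(H^{-q}\E\Phi(\delta_I)+\E\Phi(\hat\Xi_I)\big).
\]
\end{Lemma}

\begin{proof}
Let $L=2^j$. For $t\in[I^-,I^+]$, let $A_t$ be the trace of the bracket of $\E_\cdot(M_I)$ at time $t$. Put $A=A_{I^+}=[M_I]^2$ and
\[
\Pi_t=\E_t(A)-A_t=\E_t|M_I-\E_t(M_I)|^2 .
\]
Take $t\in[k-1,k]$ in \eqref{tree}. The terms $M_{J_i'}$ to the left of $k$ are $\G_t$-measurable. Those to the right satisfy
\[
(\E_t|M_{J_i'}|^2)^{1/2}\leq\sqrt d\,\big(\sigma2^{i/2}+(\E_t\xi_{J_i'}^2)^{1/2}\big)\leq\sqrt d\,(\sigma2^{i/2}+\chi_{J_{i+1}}).
\]
Hence $\Pi_t^{1/2}\leq3\sqrt d(\sigma\sqrt L+\Xi_I)$. By continuity, $\sup_t\Pi_t\leq18d(\sigma^2L+\Xi_I^2)$. For $\sigma=0$, the Garsia--Neveu inequality concludes the proof.

Let $\sigma=1$ and $\eta=2^{-q-p_1/2}$. Stop when $A_t$ first exceeds $s$ and apply the conditional Markov inequality. This gives
\[
\PP(A>2s)\leq\eta\PP(A>s)+\PP(\sup_t\Pi_t>\eta s).
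\]
Put $s_i=2^i\cdot36dL/\eta$ and $y_i=\phi(s_i)\PP(A>s_i)$ for $i\geq0$. Then
\[
y_{i+1}\leq2^{-q}y_i+C_q\,\phi(2^iL)\PP(\Xi_I^2>2^iL).
\]
Since $\phi(2s)\geq2\phi(s)$, we have $\sum_{i\geq0}\phi(2^iL)\PP(\Xi_I^2>2^iL)\leq2\E\Phi(\hat\Xi_I)$. Hence, for every $m\geq0$,
\[
\E\big(\phi(A)\ind_{A>s_m}\big)\leq C\sum_{i\geq m}y_i\leq C2^{-qm}y_0+C_q\E\Phi(\hat\Xi_I).
\]
Next, $[M_I]\leq\sqrt d(\sqrt L+\delta_I)$, so that $[M_I]\leq2\sqrt d\,\delta_I$ on $\{A>4dL\}$. Thus both $y_0$ and $\E\Phi(h_I)$ are at most $C\E\Phi(\delta_I)$. The second bound proves the lemma when $H^2L<s_0$. Otherwise, take the largest $m$ with $s_m\leq H^2L$.
\end{proof}

\begin{Lemma}\label{lemStep}
Let $\sigma=1$ and let $\Phi$ be admissible. For $l\geq0$, $k\geq1$, $K=2^k$ and $H\geq2\sqrt d$,
\[
\E\Phi(\delta_{l+k})\leq CH^{p_1}\E\Phi(\delta_l)+CK^{p_1}\Big(\E\Phi(h_l)+\sum_{i=l}^{l+k}\E\Phi(\zeta_i)\Big).
\]
The constant $C$ does not depend on $K$ or $H$.
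\end{Lemma}

\begin{proof}
Let $L=2^l$ and let $J$ have level $l+k$. Below, $I$ runs over the $K$ blocks of level $l$ in $J$, and $I'$ over the $K-1$ blocks of higher level in $J$. We have $M_J=\sum_IM_I+\sum_{I'}N_{I'}$. The martingales $\E_\cdot(M_I)$ move on disjoint intervals. So \eqref{KW} gives
\[
\delta_J\leq D\Big(\sum_I\langle M_I\rangle,KL\,\Id\Big)+\sum_{I'}[N_{I'}] .
\]
Let $T_I=(\langle M_I\rangle-L\,\Id)\ind_{[M_I]\leq H\sqrt L}$. Then
\[
\|T_I\|\leq2H\sqrt L\,\delta_I,\qquad\|\langle M_I\rangle-L\,\Id-T_I\|\leq h_I^2 ,
\]
and consequently $\|\E_{I^-}(T_I)\|\leq\xi_I^2+2\sqrt L\,\xi_I+\E_{I^-}(h_I^2)$.

If $s=\|V-KL\,\Id\|$, then $D(V,KL\,\Id)\leq\min(s/\sqrt{KL},\sqrt s)$. This function of $s$ is increasing and subadditive. Therefore
\[
\delta_J\leq\frac1{\sqrt{KL}}\Big\|\sum_I\big(T_I-\E_{I^-}(T_I)\big)\Big\|+\sum_I\big(3\xi_I+h_I+(\E_{I^-}h_I^2)^{1/2}\big)+\sum_{I'}[N_{I'}] .
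\]
The first sum is a discrete martingale. By BDG and the convexity of $\phi$, its contribution to $\E\Phi(\delta_J)$ is at most
\[
C\,\E\phi\Big(\frac1{KL}\sum_I\|T_I-\E_{I^-}(T_I)\|^2\Big)\leq\frac CK\sum_I\E\Phi(\|T_I\|/\sqrt L)\leq CH^{p_1}\E\Phi(\delta_l).
\]
There are fewer than $4K$ other terms. They are handled by \eqref{jensen} with $\eta_i=1$, and by the inequality $\E\phi(\E_{I^-}h_I^2)\leq\E\Phi(h_I)$.
\end{proof}

\subsection{Construction of the Brownian motion}\label{construction}

Let $\sigma=1$. By induction on the level $j$, we attach to each block $I$ a vector $Z_I$ and a process $B^I$, both $\G_{I^+}$-measurable, such that:
\begin{itemize}
\item $\E_{I^-}(Z_I)=0$ and $\langle Z_I\rangle=2^j\Id$;
\item $B^I$ is a standard Brownian motion on $[I^-,I^+]$, independent of $\G_{I^-}$, which starts at $0$ and ends at $Z_I$.
\end{itemize}
We extend $B^I$ by $0$ before $I^-$ and by $Z_I$ after $I^+$. The same measurable recipe is used on all blocks of a given level. At level $0$, take $B^I_t=\Gamma_t-\Gamma_{I^-}$, so that $B^I_t=\E_t(Z_I)$.

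Let $j\geq1$ and $L=2^{j-1}$. Let $\tau$ be the first time at which the bracket of $\E_\cdot(M_{I_1})$ has norm $3L/2$, with $\tau=I_1^+$ if there is no such time. Define
\[
\bar M=\E(M_{I_1}|\G_\tau),\qquad a_I=\big(2\,\Id-\langle\bar M\rangle/L\big)^{1/2},\qquad Z_I=\bar M+a_IZ_{I_2}.
\]
The matrix $a_I$ is $\G_{I_1^+}$-measurable, with spectrum in $[1/\sqrt2,\sqrt2]$. Hence $\E_{I^-}(Z_I)=0$ and
\[
\langle Z_I\rangle=\langle\bar M\rangle+La_I^2=2L\,\Id .
\]
The stochastic exponential of $iu\cdot\E_t(Z_I)$ is bounded, so $\E_{I^-}(e^{iu\cdot Z_I})=e^{-L|u|^2}$. Thus $Z_I$ is normal and independent of $\G_{I^-}$.

Write $Z_I=Z_{I_1}+r_I+a_IZ_{I_2}$, where $r_I=\bar M-Z_{I_1}$. After Brownian scaling, Proposition \ref{propBridge} applies to $B^{I_1}$ and $B^{I_2}$, with $\A_0=\G_{I^-}$ and $\A_1=\G_{I_1^+}$. We define $B^I$ as the Brownian motion that it provides. The construction does not depend on $p$ or $\Phi$.

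\begin{Notation}
Let $e_I=M_I-Z_I$ and $R_I=\max_{k\in I}|S_k-S_{I^-}-B_k^I|$. For $j\geq1$, let $\gamma_I=[r_I]+\sqrt L\,\|a_I-\Id\|$ and
\[
\Delta_I=\sup_t|\E_t(Z_I-Z_{I_1}-Z_{I_2})|+\sup_t|B_t^I-B_t^{I_1}-B_t^{I_2}| .
\]
\end{Notation}

Since $Z_I-Z_{I_1}-Z_{I_2}=r_I+(a_I-\Id)Z_{I_2}$, Proposition \ref{propBridge} and BDG give
\begin{equation}\label{Delta}
\E\Phi(\Delta_I)\leq C\E\Phi(\gamma_I)
\end{equation}
for every admissible $\Phi$. The process $\E_t(Z_I)-B_t^I$ is the sum, over the blocks $J\subset I$ of positive level, of
\[
\E_t(Z_J-Z_{J_1}-Z_{J_2})-(B_t^J-B_t^{J_1}-B_t^{J_2}),
\]
where $J_1,J_2$ are the halves of $J$. This term vanishes for $t\notin J$. So, for integers $k\in I$,
\begin{equation}\label{pointwise}
|S_k-S_{I^-}-B_k^I|\leq|S_k-S_{I^-}-\E_k(M_I)|+|\E_k(e_I)|+\sum_{J\subset I,\ J\ni k}\Delta_J ,
\end{equation}
with $\Delta_J=0$ at level $0$. By \eqref{martapprox},
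\begin{equation}\label{R}
R_I\leq2\Xi_I+\sup_t|\E_t(e_I)|+\sum_{i=1}^j\ \max_{J\subset I\text{ of level }i}\Delta_J .
\end{equation}

We now bound $e_I$ and $\gamma_I$. We claim that
\begin{equation}\label{stop}
[M_{I_1}-\bar M]+\sqrt L\,\|a_I-\Id\|\leq C\delta_{I_1}.
\end{equation}
If $\tau=I_1^+$, the first term vanishes and $\|a_I-\Id\|\leq\|a_I^2-\Id\|\leq3\delta_{I_1}/\sqrt L$. Otherwise $\|\langle M_{I_1}\rangle\|\geq3L/2$, so that $\delta_{I_1}\geq\sqrt L/5$. In that case \eqref{stop} follows from $\|a_I-\Id\|\leq1$ and $[M_{I_1}-\bar M]\leq[M_{I_1}]\leq\sqrt d(\sqrt L+\delta_{I_1})$.

From the definitions,
\[
e_I=N_I+(M_{I_1}-\bar M)+(\Id-a_I)Z_{I_2}+e_{I_2},\qquad r_I=e_{I_1}-(M_{I_1}-\bar M).
\]
Moreover $[r_I]\leq[\bar M]+[Z_{I_1}]\leq C\sqrt L$. With \eqref{stop}, we obtain
\begin{equation}\label{rec}
[e_I]\leq[e_{I_2}]+\zeta_I+C\delta_{I_1},\qquad\gamma_I\leq C\min\big(2^{j/2},\,[e_{I_1}]+\delta_{I_1}\big).
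\end{equation}
At level $0$, $[e_I]\leq\zeta_I+\sqrt d$.

\begin{Lemma}\label{lemErr}
Let $\Phi$ be admissible and put $u_i=\E\Phi(\chi_i)+\E\Phi(\hat\Xi_i)$. Then, with $\gamma_0=0$,
\[
\E\Phi([e_j])+\E\Phi(\gamma_j)\leq C\sum_{i=0}^j2^{(j-i)/2}u_i .
\]
\end{Lemma}

\begin{proof}
Combine Lemmas \ref{lemLarge} and \ref{lemStep} with $H=K^{1/(8p_1)}$ and $q=8p_1^2$, so that $K^{p_1}H^{-q}=1$. The coefficient of $\E\Phi(\delta_l)$ is then at most $CK^{1/8}$, with $C$ independent of $K$. Fix $K=2^k$ so large that this is at most $K^{1/4}$ and that $H\geq2\sqrt d$. We get
\[
\E\Phi(\delta_{l+k})\leq2^{k/4}\E\Phi(\delta_l)+C\sum_{i=l}^{l+k}u_i .
\]
For $I$ of level $l<k$, we have $\delta_I\leq2^{l/2}+\sum_{J\subset I}[N_J]$. By \eqref{one}, $\E\Phi(\delta_l)\leq C\sum_{i\leq l}u_i$ for these $l$. By iteration,
\begin{equation}\label{delta}
\E\Phi(\delta_l)\leq C\sum_{i\leq l}2^{(l-i)/4}u_i\qquad(l\geq0).
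\end{equation}
By \eqref{rec} and \eqref{one}, $[e_j]+\gamma_j$ is at most a constant times a sum of variables $\chi_J$ and $\delta_J$, with a bounded number of terms at each level $l\leq j$. Inequality \eqref{jensen} with weights $2^{-(j-l)/(2p_1)}$ gives
\[
\E\Phi([e_j])+\E\Phi(\gamma_j)\leq C\sum_{l\leq j}2^{(j-l)/2}\big(u_l+\E\Phi(\delta_l)\big).
\]
It remains to insert \eqref{delta}.
\end{proof}

If $\sigma=0$, we take $B^I=0$ and define $R_I$ as above. Then $R_I\leq2\Xi_I+\sup_t|\E_t(M_I)|$.

In both cases, the Brownian motion of Theorem \ref{thIneq} is
\begin{equation}\label{defB}
B=B^{(0,1]}+\sum_{j\geq0}B^{(2^j,2^{j+1}]} .
\end{equation}
Each $B^I$ is $\G_{I^+}$-measurable and independent of $\G_{I^-}$. So $B$ is a Brownian motion with covariance $\Sigma$, independent of $\F_0$.

\subsection{Proofs of Theorems \ref{thEquiv} and \ref{thIneq}}

Let $p>2$. Take $p_1=p+1$, fix $p_0$ with $\max(2,p-1)<p_0<p$, and set
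\[
\Phi(s)=s^{p_1}\quad(s\leq1),\qquad\Phi(s)=1+\frac{p_1}{p_0}(s^{p_0}-1)\quad(s\geq1).
\]
This function is admissible, and $\min(s^{p_0},s^{p_1})\leq\Phi(s)\leq C\min(s^{p_0},s^{p_1})$. There is $c\in(0,\infty)$ such that, for every random variable $V\geq0$,
\begin{equation}\label{mellin}
\int_0^\infty x^{p-1}\E\Phi(V/x)\,dx=c\,\E(V^p).
\end{equation}

\begin{Proposition}\label{propSum}
For $m\geq0$, let $F_m(x)=\max_{j\leq m}2^{-j}\E\Phi(R_j/x)$. Put $\mu_i=2^{-i/p}\|\chi_i\|_p$ and $\Lambda=\sum_{i\leq m}\mu_i$. Then
\[
\int_0^\infty x^{p-1}F_m(x)\,dx\leq C\Lambda^p .
\]
\end{Proposition}

\begin{proof}
All levels below are at most $m$.

\smallskip
\noindent{\it Step 1: the first two terms of \eqref{R}.} Omitting the indices with $\mu_i=0$, put $\lambda_i=\mu_i/\Lambda$ and
\[
g(x)=\sum_i\lambda_i2^{-i}\E\Phi\big(\chi_i/(\lambda_ix)\big).
\]
By \eqref{mellin}, $\int_0^\infty x^{p-1}g(x)dx=c\sum_i\lambda_i^{1-p}\mu_i^p=c\Lambda^p$. Apply \eqref{jensen} with the weights $\lambda_i$, and bound each maximum by a sum. This gives
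\begin{equation}\label{Xi}
\E\Phi(\Xi_j/x)\leq2^jg(x).
\end{equation}
If $\sigma=0$, Lemma \ref{lemLarge} and BDG yield $F_m\leq Cg$, and the proof is complete. Assume $\sigma=1$. Lemma \ref{lemErr} for $\Phi(\cdot/x)$, together with BDG and \eqref{Xi}, gives
\[
\E\Phi\big(\sup_t|\E_t(e_j)|/x\big)\leq C\sum_{i\leq j}2^{(j-i)/2}2^ig(x)\leq C2^jg(x).
\]

\noindent{\it Step 2: one variable $\Delta_j$.} Let $\pi_i=\E(2^{-i/2}\hat\Xi_i)^{p_0}$. By \eqref{Xi}, $\pi_i\leq2^ig(2^{i/2})$. Since $g$ is nonincreasing,
\[
\sum_i2^{i(p/2-1)}\pi_i\leq\sum_i2^{ip/2}g(2^{i/2})\leq C\Lambda^p .
\]
Put $\pi_j'=\sum_{i\leq j}2^{(j-i)(1-p_0)/2}\pi_i$. Since $p_0>p-1$, we also have
\begin{equation}\label{pi}
\sum_j2^{j(p/2-1)}\pi_j'\leq C\Lambda^p .
\end{equation}

Let $y=\min(x,2^{j/2})$. The bound $\gamma_j\leq C2^{j/2}$ implies $\Phi(\gamma_j/x)\leq C(y/x)^{p_1}\Phi(\gamma_j/y)$. We apply Lemma \ref{lemErr} to $\Phi(\cdot/y)$. In the resulting bound, $(y/x)^{p_1}\Phi(\chi_i/y)\leq\Phi(\chi_i/x)$ and
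\[
(y/x)^{p_1}\E\Phi(\hat\Xi_i/y)\leq C(y/x)^{p_1}(2^{i/2}/y)^{p_0}\pi_i\leq C2^{-(j-i)p_0/2}\pi_i\,\Phi(2^{j/2}/x).
\]
With \eqref{Delta}, we obtain for all $x>0$
\begin{equation}\label{twoparts}
\E\Phi(\Delta_j/x)\leq Cg_j(x)+C\pi_j'\Phi(2^{j/2}/x),\qquad g_j(x)=\sum_{i\leq j}2^{(j-i)/2}\E\Phi(\chi_i/x).
\end{equation}
By \eqref{mellin}, $2^{-j}\int_0^\infty x^{p-1}g_j(x)dx=c\,\nu_j^p$, where $\nu_j^p=\sum_{i\leq j}2^{-(j-i)/2}\mu_i^p$. Note that $\nu_j>0$ by \eqref{one}, and that $\sum_j\nu_j\leq C\Lambda$.

\smallskip
\noindent{\it Step 3: the last term of \eqref{R}.} Let $\omega(s)=\min(s,1/s)^\alpha$, where $\alpha=(p-p_0)/(2p_1)$. For $x>0$, put $s_i=2^{i/2}/x$ and $\eta_i=\nu_i/\Lambda+\omega(s_i)$. Then $\sum_i\eta_i\leq C$ uniformly in $x$. Use \eqref{jensen}, then \eqref{twoparts} and the monotonicity of $\eta\Phi(s/\eta)$. For $I$ of level $j$,
\begin{align*}
2^{-j}\E\Phi\Big(\frac1x\sum_{i=1}^j\max_J\Delta_J\Big)&\leq C\sum_{i=1}^m2^{-i}\eta_i\E\Phi\big(\Delta_i/(\eta_ix)\big)\\
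&\leq C\sum_{i=1}^m2^{-i}\Big(\frac{\nu_i}\Lambda\,g_i\Big(\frac{\nu_ix}\Lambda\Big)+\pi_i'\,\omega(s_i)^{-p_1}\Phi(s_i)\Big).
\end{align*}
The right-hand side does not depend on $j$. Its integral against $x^{p-1}dx$ is at most
\[
C\Lambda^{p-1}\sum_i\nu_i+C\sum_i2^{i(p/2-1)}\pi_i'\int_0^\infty s^{-p-1}\omega(s)^{-p_1}\Phi(s)\,ds .
\]
The last integral is finite, because $\alpha p_1<p-p_0<p_1-p$. By \eqref{pi}, the total is at most $C\Lambda^p$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thIneq}.} The lower bounds were proved in Section \ref{prelim}. By Proposition \ref{propSum}, \eqref{mellin} and the bound \eqref{chi} for $\chi_i$,
\[
\|R_j\|_p\leq C2^{j/p}\Big(\|X_0\|_p+\sum_{i\leq j}2^{-i/p}\rho_p(2^i)\Big).
\]
The blocks in \eqref{defB} that meet $(0,n]$ have length at most $n$. Summing over them gives the bound for $B$ in \eqref{mainineq}. For $\kappa_p(n)$, use the binary expansion of $n$ to split $(0,n]$ into blocks of distinct levels. The sum of the corresponding $B^I$ is a $\G_n$-measurable Brownian motion on $[0,n]$, independent of $\F_0$. Its maximal error has $\LL^p$-norm at most $\sum_{2^j\leq n}\|R_j\|_p$. This proves (a).

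Under \eqref{series}, monotone convergence shows that $F=\sup_mF_m$ satisfies $\int_0^\infty x^{p-1}F(x)dx<\infty$. Since $F$ is nonincreasing, for every $\varepsilon>0$,
\[
\sum_{j\geq0}\PP\big(R_{(2^j,2^{j+1}]}>\varepsilon2^{j/p}\big)\leq\sum_{j\geq0}2^jF(\varepsilon2^{j/p})<\infty .
\]
So $R_{(2^j,2^{j+1}]}=o(2^{j/p})$ almost surely, and (b) follows by summation. \qed

\medskip
\noindent{\it Proof of Theorem \ref{thEquiv}.} In view of the lower bounds, it is enough to pass from $\rho_p$ to $\kappa_p$. Write $\rho_p(2^j)=\varepsilon_jb_{2^j}$. For $2^j\leq n$ we have $b_{2^j}\leq(2^j/n)^\beta b_n$. By \eqref{mainineq},
\[
\frac{\kappa_p(n)}{b_n}\ll n^{1/p-\beta}+\sum_{2^j\leq n}\varepsilon_j(2^j/n)^{\beta-1/p}.
\]
This is bounded if $(\varepsilon_j)$ is bounded, and tends to $0$ if $\varepsilon_j\to0$. \qed

\subsection{Proof of Theorem \ref{thExp}}

We know that $\rho_p\leq2w_p$. The function $x\mapsto(|x|-\sqrt n\log n)_+$ is $1$-Lipschitz, and its norm in $\LL^p(G_{n\Sigma})$ is bounded in $n$. Hence $t_p(n)\leq w_p(n)+O(1)$. Conversely, $w_p(n)\leq\|S_n-B_n\|_p+\rho_p(n)$. So it suffices to prove the following: if $\beta>0$ and $\rho_p(n)+t_p(n)\ll n^\beta$, then $\|S_n-B_n\|_p\ll n^{\beta+2\varepsilon}$ for every $\varepsilon\in(0,1)$.

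We reduce to $\Sigma=\Id$ and use $\Phi(s)=s^p$. Constants may now depend on the sequence, on $\beta$ and on $\varepsilon$. Let $n=2^j$ with $j$ large. Choose $k=\lceil\varepsilon j\rceil$, $K=2^k$ and $H=n^{\varepsilon^2}$.

Let $L=2^l\leq n$. The assumption on $t_p$ gives a decomposition $S_L=V+V'$ with $|V|\leq C\sqrt L\log L$ and $\|V'\|_p\leq CL^\beta$. Since $[M_{(0,L]}]\leq[S_L]\leq[V]+[V']$,
\[
h_l\leq2[V']+2[V]\ind_{[V]>H\sqrt L/2}.
\]
For $q>p$, the $p$-th moment of the last term is at most $C_qL^{p/2}(\log L)^qH^{p-q}$. For $q$ large enough, this is bounded uniformly in $L\leq n$. So $\|h_l\|_p\leq Cn^\beta$. By Lemma \ref{lemStep} and \eqref{chi},
\[
\|\delta_{l+k}\|_p\leq CH\|\delta_l\|_p+CKn^\beta\qquad(l+k\leq j).
\]
For $l<k$ we have $\|\delta_l\|_p\leq CK$. After at most $1/\varepsilon$ iterations,
\[
\|\delta_j\|_p\ll H^{1/\varepsilon}Kn^\beta\ll2^{j(\beta+2\varepsilon)}.
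\]
By \eqref{rec}, \eqref{Delta} and BDG, the same bound holds for $\|e_j\|_p$ and $\|\Delta_j\|_p$. Now \eqref{martapprox} and \eqref{pointwise} involve a bounded number of blocks at each level. Hence
\[
\max_{k'\in I}\|S_{k'}-S_{I^-}-B_{k'}^I\|_p\ll2^{j(\beta+2\varepsilon)}
\]
for $I$ of level $j$. We conclude by summing over the blocks in \eqref{defB}. \qed

\subsection{Proofs of Corollary \ref{corForget} and Proposition \ref{propEnd}}

\noindent{\it Proof of Corollary \ref{corForget}.} Let $\omega_n=\|W_p(P_{S_n|\F_0},P_{S_n})\|_p$. The triangle inequality through $G_{n\Sigma}$ gives $\omega_n\leq2\kappa_p(n)$.

Conversely, assume $\omega_n\ll n^\beta$. Both $\|\E_0(S_n)\|_p$ and $\|D({\rm Var}(S_n|\F_0),{\rm Var}\,S_n)\|_p$ are at most $\omega_n$. For a unit vector $u$, put $s_n=\|u\cdot S_n\|_2$ and $m_n=\|u\cdot\E_0(S_n)\|_2$. By orthogonality,
\[
\big\|u\cdot\big(S_{2n}-\E_n(S_{2n}-S_n)\big)\big\|_2^2=2s_n^2-m_n^2 .
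\]
So $|s_{2n}-\sqrt2s_n|\leq2m_n\leq2\omega_n$. Since $\beta<1/2$, the matrices $2^{-j}{\rm Var}\,S_{2^j}$ converge to some $\Sigma$, and $D({\rm Var}\,S_{2^j},2^j\Sigma)\ll2^{j\beta}$. Thus $\rho_p(2^j)\ll2^{j\beta}$, and \eqref{mainineq} applies. \qed

\medskip
\noindent{\it Proof of Proposition \ref{propEnd}.} Let $z$ be a Haar distributed $2$-adic integer. Let $(\varepsilon_k)$ be iid standard normal variables independent of $z$, and put $Y_k=(z+k,\varepsilon_k)$. For $N$ a power of $2$, let $|a|_N$ be the distance from $a$ to $0$ in $\Z/N\Z$. Set
\[
g_N(k)=N^{1/p}\log\frac{1+|z+k|_N}{1+|z|_N}.
\]
This process is $\F_0$-measurable and has stationary increments. Since $z$ is uniform modulo $N$,
\[
\|g_N(n)\|_p^p\leq4\sum_{i\geq1}\log^p(1+n/i)\leq Cn .
\]
By \eqref{mainineq} with $\Sigma=0$, we get $\|\max_{k\leq n}|g_N(k)|\|_p\leq Cn^{1/p}\log(2n)$, uniformly in $N$. On the other hand, $g_N$ has period $N$ and oscillation $N^{1/p}\log(1+N/2)$. So $\max_{k\leq N}|g_N(k)|$ lies between half of this number and this number.

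Let $N_m=2^{(m!)^2}$ and $g=\sum_{m\geq1}g_{N_m}/m!$. Define $X_k=\varepsilon_k+g(k)-g(k-1)$. Then $w_p(n)=\|g(n)\|_p\ll n^{1/p}$. For every Brownian motion independent of $\F_0$, we have $\E_0(S_k-B_k)=g(k)$. Hence $\kappa_p(n)\geq\|\max_{k\leq n}|g(k)|\|_p$. Separating the $m$-th term of $g$ from the later and the earlier ones, we obtain for $m\geq2$
\[
\kappa_p(N_m)\geq\Big(\frac1{4\,m!}-\frac C{(m+1)!}\Big)N_m^{1/p}\log N_m-CN_{m-1}^{1/p}\log N_{m-1}.
\]
Therefore $N_m^{-1/p}\kappa_p(N_m)\to\infty$. \qed

\section{Annex: moving the endpoint of a Brownian motion}\label{annex}

This section proves the result used in Section \ref{construction}. It does not rely on the rest of the paper, apart from the definition of admissible functions and the Garsia--Neveu inequality.

\begin{Proposition}\label{propBridge}
Let $\A_0\subset\A_1$ be complete $\sigma$-algebras. Let $B^1,B^2$ be standard Brownian motions in $\R^d$ indexed by $[0,1]$. Assume that $B^1$ is $\A_1$-measurable and independent of $\A_0$, and that $B^2$ is independent of $\A_1$. Let $r\in\LL^2$ be an $\A_1$-measurable vector, and let $a$ be an $\A_1$-measurable symmetric matrix with spectrum in $[1/2,2]$. Assume that
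\[
Z=B_1^1+r+aB_1^2
\]
has law $G_{2\Id}$ and is independent of $\A_0$.

Then there is a standard Brownian motion $B$ on $[0,2]$, measurable with respect to $\A_1\vee\sigma(B^2)$ and independent of $\A_0$, such that $B_2=Z$ and, for every admissible $\Phi$,
\[
\E\Phi\Big(\sup_{t\leq2}\big|B_t-B^1_{t\wedge1}-B^2_{(t-1)_+}\big|\Big)\leq C\,\E\Phi\big(|r|+\|a-\Id\|\big).
\]
The constant $C$ depends only on $p_0$, $p_1$ and $d$.
\end{Proposition}

\begin{proof}
Put $\gamma=|r|+\|a-\Id\|$, $N=B_1^2$ and $\bar N=r+aN$.

\smallskip
\noindent{\it Construction.} Define $d\QQ={\mathcal E}\,d\PP$, where
\[
{\mathcal E}=\det(a)\exp\big((|N|^2-|\bar N|^2)/2\big).
\]
Then $\QQ$ is a probability measure, equivalent to $\PP$ and equal to $\PP$ on $\A_1$. Under $\QQ$, the vector $\bar N$ is standard normal and independent of $\A_1$. Since $Z=B_1^1+\bar N$, under $\QQ$ the pair $(B^1,Z)$ is independent of $\A_0$. It is distributed as a Brownian path on $[0,1]$ together with its value at time $2$.

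Let $(\HH_t)_{t\leq1}$ be the augmented filtration generated by $\A_0$, $Z$ and $B^1$. By the usual decomposition of the Brownian bridge,
\[
b_t=B_t^1-\int_0^t\frac{Z-B_s^1}{2-s}\,ds
\]
is a $\QQ$-Brownian motion independent of $\A_0\vee\sigma(Z)$. Moreover
\[
B^1=\Psi(Z,b),\qquad\Psi(z,b)_t=\frac{tz}2+(2-t)\int_0^t\frac{db_s}{2-s}.
\]
So $(\HH_t)$ is generated by $\HH_0$ and $b$.

Let $\ell_t=\E({\mathcal E}|\HH_t)$. The density of $\PP$ with respect to $\QQ$ on $\HH_t$ is $1/\ell_t$. By martingale representation, there is a predictable process $u$ such that
\[
\frac{\ell_0}{\ell_t}=\exp\Big(\int_0^tu_s\cdot db_s-A_t\Big),\qquad A_t=\frac12\int_0^t|u_s|^2ds .
\]
By Girsanov's theorem, $b_t'=b_t-\int_0^tu_s\,ds$ is an $(\HH_t)$-Brownian motion under $\PP$. In particular it is independent of $\HH_0$. Set $B=\Psi(Z,b')$ on $[0,1]$, and
\[
B_{1+t}=B_1+t(Z-B_1)+(B_t^2-tN),\qquad0\leq t\leq1 .
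\]
Under $\PP$, the pair $(Z,b')$ is independent of $\A_0$ and has the law of $(Z,b)$ under $\QQ$. The bridge $(B_t^2-tN)$ is independent of $\A_1\vee\sigma(N)$, which contains $\HH_1$. Hence $B$ is a Brownian motion independent of $\A_0$, and $B_2=Z$.

On $[0,1]$ we have $|B_t-B_t^1|\leq\int_0^1|u_s|ds\leq\sqrt{2A_1}$. On $[1,2]$ we use
\[
B_{1+t}-B_1^1-B_t^2=(1-t)(B_1-B_1^1)+t(\bar N-N),
\]
where $|\bar N-N|\leq\gamma(1+|N|)$. Since $N$ is independent of $\gamma$, it remains to prove that
\begin{equation}\label{energy}
\E\phi(A_1)\leq C\E\Phi(\gamma).
\end{equation}

\noindent{\it The energy of the drift.} We also have $|\bar N-N|\leq2\gamma(1+|\bar N|)$. Therefore
\begin{equation}\label{logE}
|\log{\mathcal E}|\leq C(\gamma+\gamma^2)\big(1+\min(|N|,|\bar N|)\big)^2 ,
\end{equation}
and $\log{\mathcal E}$ is integrable. Next, $\log(\ell_0/\ell_t)=\int_0^tu_s\cdot db_s'+A_t$. Let $\tau\leq1$ be a stopping time, and let $\tau_n=\inf\{t\geq\tau:A_t-A_\tau\geq n\}\wedge1$. Then
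\[
\E(A_{\tau_n}-A_\tau|\HH_\tau)=\log\ell_\tau-\E(\log\ell_{\tau_n}|\HH_\tau).
\]
By Jensen's inequality, $\log\ell_{\tau_n}\geq\E(\log{\mathcal E}|\HH_{\tau_n})$. Letting $n\to\infty$, we get
\begin{equation}\label{potential}
\E(A_1-A_\tau|\HH_\tau)\leq\log\ell_\tau-\E(\log{\mathcal E}|\HH_\tau).
\end{equation}
For $\tau=0$, since $\E\log\ell_0\leq0$, this gives
\[
\E A_1\leq-\E\log{\mathcal E}=\E\big(\tfrac12|r|^2+\tfrac12{\rm tr}(a^2-\Id)-\log\det a\big)\leq C\E(\gamma^2).
\]
This is \eqref{energy} when $p_0=p_1=2$.

Assume now that $p_0>2$. For $y>0$ and $z\geq0$,
\[
\log(y+z)\leq y-1+3\log(1+z).
\]
For $z\leq1$, this follows from $\log(y+z)\leq y+z-1$. For $z>1$, it follows from $y+z\leq(1+y)(1+z)$. Apply it with $y=\E({\mathcal E}\wedge2|\HH_\tau)$ and $z=\E(({\mathcal E}-2)_+|\HH_\tau)$. Then \eqref{potential} yields $\E(A_1-A_\tau|\HH_\tau)\leq\E(\Theta+3\Theta'|\HH_\tau)$, where
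\[
\Theta=|{\mathcal E}\wedge2-1-\log{\mathcal E}|,\qquad\Theta'=\log\Big(1+\sup_{t\leq1}\E\big(({\mathcal E}-2)_+|\HH_t\big)\Big).
\]
By the Garsia--Neveu inequality, $\E\phi(A_1)\leq C\E\phi(\Theta)+C\E\phi(\Theta')$.

By \eqref{logE},
\[
\Theta\leq C\min(|\log{\mathcal E}|,|\log{\mathcal E}|^2)\leq C\gamma^2(1+|N|)^4 .
\]
Hence $\E\phi(\Theta)\leq C\E\Phi(\gamma)$, by independence.

For $\Theta'$, Doob's inequality gives $\PP(\Theta'>s)\leq\QQ({\mathcal E}>2)/(e^s-1)$. Admissibility implies $\phi'(s)\leq C\phi(1)(s^{p_0/2-1}+s^{p_1/2-1})$. Since $p_0>2$,
\[
\E\phi(\Theta')\leq\QQ({\mathcal E}>2)\int_0^\infty\frac{\phi'(s)}{e^s-1}\,ds\leq C\Phi(1)\QQ({\mathcal E}>2).
\]
Finally, $\bar N$ is standard normal under $\QQ$ given $\A_1$. So \eqref{logE} and Markov's inequality give $\QQ({\mathcal E}>2)\leq C\E\min(1,\gamma^{p_1})$. Since $\Phi(1)\min(1,\gamma^{p_1})\leq\Phi(\gamma)$, this proves \eqref{energy}.
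\end{proof}

\end{document}
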